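\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\H{\mathcal H}
\def\A{\mathcal A}
\def\Sch{\mathcal S}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\m{\mathfrak m}
\def\eps{\varepsilon}
\def\ov{\overline}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Control of the Gross-Pitaevskii equation by its trap]{On the control of the Gross-Pitaevskii equation by the frequencies of its trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Schr\"odinger equation on $\R^d$ in a harmonic trap whose frequencies are the only controls. Without the cubic term, a Gaussian stays Gaussian. We prove that with this term, in any prescribed time, the ground state can be steered arbitrarily close in $L^2$ to every state which has the same mass and the reflection symmetries of the trap. From a generic Schwartz initial condition, a single frequency suffices to approach every state of the same mass.
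\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}

Let $d\geq1$ and $\sigma=\pm1$. This paper deals with the bilinear control problem
\begin{equation}\label{GP}
\left\{\begin{aligned}
&i\partial_t\psi+H\psi=\sum_{j=1}^du_j(t)x_j^2\,\psi-\sigma|\psi|^2\psi,\qquad (t,x)\in[0,T]\times\R^d,\\
&\psi(0,x)=\psi_0(x),
\end{aligned}\right.
\end{equation}
where
$$H=-\Delta+|x|^2=\sum_{j=1}^dH_j,\qquad H_j=-\partial_{x_j}^2+x_j^2 .$$
The case $\sigma=1$ is defocusing. The total potential is $\sum(1-u_j(t))x_j^2$, so the trap stays quadratic and only its frequencies vary. When $u_2=\dots=u_d=0$, and in particular when $d=1$, this is the equation of Chambrion and Thomann \cite{CT} with control potential $K(x)=x_1^2$.

For several classes of potentials $K$, it is proved in \cite{CT} that the attainable set is a countable union of compact sets, as in the linear theory of Ball, Marsden and Slemrod \cite{BMS}. Thus the non-linear term is of no help for exact controllability in these settings. For $K(x)=x$ the attainable set is even finite dimensional, with or without the non-linear term \cite{MR,ILT}. Quadratic control potentials do not improve the linear equation: it preserves Gaussians, and it is not approximately controllable in any time \cite[Section 1.2]{BP1}.

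For local exact controllability of non-linear Schr\"odinger equations on an interval, we refer to \cite{BL,BLT}. Global results are recent, and start from the control of phases of Duca and Nersesyan \cite{DN}. Small-time approximate controllability was obtained in \cite{BP2} for linear equations and in \cite{BCP} for the logarithmic equation. For polynomial non-linearities on tori, see \cite{N1,BDR}, and see \cite{N2} for global exact controllability on the circle. In these global results the control potentials are rich enough to control the linear equation, and the non-linearity is a perturbation to be overcome. This approach cannot work for \eqref{GP}.

Our aim is to show that \eqref{GP} is approximately controllable \emph{because of} the cubic term. Effects of this kind are known for additive controls \cite{AS,Sar}, and trap modulation is known in physics to excite short waves in a condensate \cite{SLV,EAH}. To our knowledge, no density result was available for \eqref{GP}.

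For $k\in\Z$, let $\H^k$ be the harmonic Sobolev space with norm $\|H^{k/2}f\|_{L^2}$. We work in the algebra
$$\H=\H^{d+2}(\R^d),$$
whose norm is written $\|\cdot\|$. For smooth controls, \eqref{GP} is locally well-posed in $\H$ and conserves the $L^2$ norm (see \cite{Carles}). The \emph{attainable set} $\A_T(\psi_0)$ is the set of the states $\psi(T)$, where $u$ ranges over the controls in $\mathcal C_c^\infty((0,T);\R^d)$ for which the solution exists in $\mathcal C([0,T];\H)$.

\subsection{Controllability from the ground state}

We call a function \emph{even} if it is even in each variable $x_j$. This property is preserved by \eqref{GP}. Let $h_0(x)=\pi^{-d/4}e^{-|x|^2/2}$. When $\sigma=1$ and $d\leq3$, the \emph{ground state} of norm $\mu$ is the unique positive minimiser of
$$\int_{\R^d}\Big(|\nabla\psi|^2+|x|^2|\psi|^2+\frac12|\psi|^4\Big)dx$$
under the constraint $\|\psi\|_{L^2}=\mu$. It is an even Schwartz function.

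\begin{thm}\label{thm1}
Let $d\geq1$, $\sigma=\pm1$ and $\mu>0$. Let $\psi_0$ be the Gaussian $\mu h_0$ or, if $\sigma=1$ and $d\leq3$, the ground state of norm $\mu$. Then for every $T>0$, the closure of $\A_T(\psi_0)$ in $L^2(\R^d)$ is
$$\big\{\psi\in L^2(\R^d)\;:\;\psi\text{ is even},\ \|\psi\|_{L^2}=\mu\big\}.$$
\end{thm}

Mass and symmetry are therefore the only obstructions, and no smallness is required. The attainable set is dense in this sphere, but it is also meagre, since $\H$ is a countable union of compact subsets of $L^2$.

The main difficulty is that the cubic term has a fixed sign. Fast modulations of the trap produce the maps $\psi\mapsto e^{i\sigma s|\psi|^2}\psi$ only for $s\geq0$, so their commutators are not available. We use an instability instead. A suitable ripple of size $1/L$ in the density turns the map with $s=L$ into multiplication by a prescribed phase, and such a ripple can be grown from a seed of size $L^{-M}$, for any $M$ (Section \ref{sec3}). Near the Gaussian, the controls can create these seeds one Hermite mode at a time, by parametric resonance (Section \ref{sec4}).

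Several tools are borrowed. The lens transform is classical \cite{CD,Carles}, and its use to contract time in a control problem comes from \cite{BP1}. Moving mass by a large phase followed by a short linear evolution is an idea of \cite{BP2}. The sensitivity of $e^{is|\psi|^2}\psi$ to the density is the mechanism behind the ill-posedness results of \cite{CCT}. For the uncontrolled resonant system we refer to \cite{HT,Fen}, and for averaging in bilinear control to \cite{Ch}.

\subsection{Generic initial conditions and a single control}

Seeds can also be found in the initial condition. This gives a result without symmetry and with one scalar control.

\begin{thm}\label{thm2}
Let $d\geq1$ and $\sigma=\pm1$, and consider
\begin{equation}\label{GP1}
i\partial_t\psi+H\psi=u(t)x_1^2\,\psi-\sigma|\psi|^2\psi,\qquad x\in\R^d .
\end{equation}
There is a dense $G_\delta$ subset $\mathcal G$ of the Schwartz space $\Sch(\R^d)$ such that, for all $\psi_0\in\mathcal G$ and all $T>0$, the attainable set of \eqref{GP1} at time $T$ is dense in $\{\psi\in L^2(\R^d):\|\psi\|_{L^2}=\|\psi_0\|_{L^2}\}$.
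\end{thm}

\begin{rem}
The controls that we construct are large, and the trap may become repulsive at some times. We do not know whether Theorem \ref{thm1} holds for every even Schwartz initial condition, nor whether the approximation can be achieved in the energy norm.
\end{rem}

\subsection{Notations}

We write $H'=H-H_1$ and $x=(x_1,x')$. For $n\in\N^d$, with $0\in\N$, we set $|n|=\sum n_j$ and $\langle n\rangle=1+|n|$, and $h_n$ is the normalised Hermite function. The torus $\T^d=(\R/2\pi\Z)^d$ carries its probability measure $d\theta$. The $L^2$ scalar product $\langle\cdot,\cdot\rangle$ is linear in the first variable. Constants $c,C>0$ may vary between occurrences, and never depend on the large integer $L$.

\section{Reduction to rotations and kicks}\label{sec2}

Define the \emph{rotations} and the \emph{kicks} by
$$R_\theta=e^{i\sum\theta_jH_j}\quad(\theta\in\R^d),\qquad \Phi_s\psi=e^{i\sigma s|\psi|^2}\psi\quad(s\geq0).$$
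Note that $R_\theta$ is $2\pi$-periodic in each $\theta_j$. A \emph{word} is a finite composition of rotations and kicks. A word is a homeomorphism of $\Sch$ and of $L^2$. It preserves the $L^2$ norm and evenness, and it commutes with constant phases. It is also a smooth diffeomorphism of $\H$, whose derivatives are bounded on bounded sets.

The maps $R_{-\theta}\Phi_sR_\theta$ form the flow of the vector field
$$Y_\theta(\psi)=i\sigma R_{-\theta}\big(|R_\theta\psi|^2R_\theta\psi\big).$$
On bounded sets of $\H$, the fields $Y_\theta$ are bounded and Lipschitz, uniformly in $\theta$. Moreover $Y_\theta(\psi)$ is continuous in $(\theta,\psi)$.

\begin{prop}\label{prop-words}
Let $\psi_0\in\H$, $T>0$, and let $\gamma$ be a word.
\begin{enumerate}
\item[$(i)$] The state $\gamma\psi_0$ belongs to the closure of $\A_T(\psi_0)$ in $\H$.
\item[$(ii)$] Assume that $\gamma$ is composed of kicks, of rotations $e^{itH_1}$ with $t\in\R$, and of rotations $e^{itH'}$ whose times $t>0$ add up to $T$. Then the same holds with $u_2=\dots=u_d=0$.
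\end{enumerate}
\end{prop}

\begin{proof}
{\it The lens transform:} Let $\lambda_1,\dots,\lambda_d$ be smooth positive functions on $[0,T]$, equal to $1$ near $0$ and $T$. Set
$$u_j=1-\lambda_j^{-4}+\frac{\ddot\lambda_j}{4\lambda_j},\qquad \kappa=\prod_j\lambda_j^{-1},\qquad \theta_j(t)=\int_0^t\lambda_j^{-2},$$
$$\psi(t,x)=\kappa^{1/2}\exp\Big(-i\sum_j\frac{\dot\lambda_j}{4\lambda_j}x_j^2\Big)\,v\Big(t,\frac{x_1}{\lambda_1},\dots,\frac{x_d}{\lambda_d}\Big).$$
Then $\psi=v$ at times $0$ and $T$, and a direct computation turns \eqref{GP} into
$$\partial_tv=i\sum_j\lambda_j^{-2}H_jv+i\sigma\kappa|v|^2v .$$
Equivalently, $v=R_{\theta(t)}z$ with $\dot z=\kappa(t)Y_{\theta(t)}(z)$. By the Gr\"onwall lemma, $v(T)$ is continuous with respect to the almost everywhere convergence of the $\lambda_j$, as long as they stay in a compact subset of $(0,\infty)$. We may therefore use step functions $\lambda_j$.

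{\it Three building blocks:} Let $\ell\to0^+$. The $\lambda_j$ which are not mentioned below are equal to $1$.

$\bullet$ Take $\lambda_j=\ell$ during a time $a\ell^2$, where $0\leq a<2\pi$. Then $\int\kappa=a\ell$, and the map which acts on $v$ tends to $e^{iaH_j}$.

$\bullet$ Take $\lambda_1=1/\ell$ during a time $t$. Then $\int\kappa=t\ell$, and the map tends to $e^{itH'}$.

$\bullet$ Repeat $\lfloor s/\ell^2\rfloor$ times the following cycle: $\lambda_1=\ell$ during a time $\ell^3$, then $\lambda_1=\ell^3$ during a time $(2\pi-\ell)\ell^6$. Each cycle increases $\theta_1$ by $2\pi$. Its first part contributes $\ell^2$ to $\int\kappa$, while $\theta_1\in[0,\ell]$ modulo $2\pi$. Its second part contributes $O(\ell^3)$. The total duration is $O(\ell)$, and so is the variation of the other angles. Thus $\int\kappa\to s$, and the measure $\kappa\,dt$ concentrates on the times at which $\theta$ is close to $0$ in $\T^d$. By the Gr\"onwall lemma, the map tends to $\Phi_s$.

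In each case, convergent initial states in $\H$ give convergent final states. For $(ii)$ we concatenate blocks, and shorten one block of the second type by $O(\ell)$ so that the total time is $T$. For $(i)$ we write $\gamma=(\gamma e^{-iTH'})e^{iTH'}$, and realise $\gamma e^{-iTH'}$ with blocks of the first and third types.
\end{proof}

\begin{lem}\label{lem-trotter}
Let $\psi\in\mathcal C([0,T];\H)$ solve one of the equations
$$\dot\psi=\int_{[0,2\pi]^d}\m(t,\theta)Y_{\theta/4}(\psi)\,d\theta,\qquad\qquad \dot\psi=iH\psi+i\sigma\kappa|\psi|^2\psi .$$
Here $\kappa\geq0$ is a constant, and $\m\geq0$ is continuous in $(t,\theta)$ except for finitely many jumps in $t$. Then $\psi(T)$ is a limit in $\H$ of states $\gamma\psi(0)$, where $\gamma$ is a word.
\end{lem}

\begin{proof}
On a time step $[t,t+h]$, replace the integral by a Riemann sum $\sum_l\m_lY_{\theta_l/4}$, where $\m_l\geq0$. The composition of the flows of the $Y_{\theta_l/4}$ at times $h\m_l$ is a word. It is $(1+Ch)$-Lipschitz on bounded sets, and it maps $\psi(t)$ to $\psi(t+h)+o(h)$, uniformly as $h$ and the mesh tend to $0$. The discrete Gr\"onwall lemma gives the result. For the second equation, apply the same argument to $z=e^{-itH}\psi$, which solves $\dot z=\kappa Y_{(t,\dots,t)}(z)$.
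\end{proof}

\section{From small oscillations to arbitrary phases}\label{sec3}

\begin{prop}\label{prop-ampli}
Let $\psi\in\Sch(\R^d)$ and $\rho=|\psi|^2$, and assume that $\partial_1\rho\neq0$ almost everywhere. Let $\phi\in\mathcal C_c^\infty(\R^d;\R)$, $\delta>0$, and let $J\geq1$ be an integer. Set
$$S=L^{1/4},\qquad\Lambda=L+JS,\qquad\eps=L^{-1-J/4}.$$
There exist finitely many functions $a_m\in\mathcal C_c^\infty(\{\partial_1\rho\neq0\})$, indexed by $m\in\Z\setminus\{0\}$ and independent of $L$, and words $\gamma_L$ made of kicks and rotations $e^{itH_1}$, with the following property. If
$$W_L=\sum_ma_me^{im\Lambda\rho}\qquad\text{and}\qquad\|\psi_L-\psi-\eps W_L\|=o(\eps),$$
then $\limsup_{L\to\infty}\|\gamma_L\psi_L-e^{i\phi}\psi\|_{L^2}\leq\delta$. If $\psi$ and $\phi$ are even, so are the $a_m$.
\end{prop}

\begin{proof}
{\it Choice of the parameters:} Observe that $\rho>0$ wherever $\partial_1\rho\neq0$. Take a real $\chi\in\mathcal C_c^\infty(\{\partial_1\rho\neq0\})$, even if $\psi$ is even, with $\|\psi\|_{L^2(\{\chi\neq1\})}\leq\delta/4$. By approximating $y\mapsto-y$ in $L^2(-\pi,\pi)$, we find a real trigonometric polynomial $f(y)=\sum_{0<|m|\leq m_0}f_me^{imy}$ such that
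\begin{equation}\label{saw}
\|\psi\|_{L^2}^2\int_{\T}|e^{i\sigma(y+f(y))}-1|^2dy\leq\delta^2/4 .
\end{equation}
Fix $\tau_0>0$ so small that $\alpha_m=\tau_0m^2(\partial_1\rho)^2$ takes its values in $(0,\pi)$ on the support of $\chi$, for $0<|m|\leq m_0$. Then $G_m=-2\sigma\rho\sin\alpha_m$ does not vanish on this support. For $0\leq j\leq J$ put
$$p_{j,m}=\frac{\chi f_me^{-i\sigma m\phi}}{2\rho\,G_m^{J-j}},\qquad P_j=\sum_mp_{j,m}e^{im\Lambda\rho}.$$
The functions $P_j$ are real, and $2\rho P_J=\chi f(\Lambda\rho-\sigma\phi)$. We choose
$$a_m=\psi\,p_{0,m},\qquad\tau=\tau_0\Lambda^{-2},\qquad\gamma_L=\Phi_L\big(e^{i\tau H_1}\Phi_S\big)^J .$$

The word $\gamma_L$ acts separately on each line $x'=$ constant. We fix $x'$ and work with functions of $x_1$. All the estimates will be uniform in $x'$. Set
$$|w|_L=\|w\|_{L^2}+L^{-1}\big(\|\partial_1w\|_{L^2}+\|x_1w\|_{L^2}\big),\qquad[b]_L=\|b\|_{L^\infty}+L^{-1}\|\partial_1b\|_{L^\infty}.$$
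The operators $e^{itH_1}$ are uniformly bounded for $|\cdot|_L$. The inequality $\|w\|_{L^\infty}\leq CL^{1/2}|w|_L$ and the Leibniz rule give
\begin{equation}\label{prod}
|bw|_L\leq C[b]_L|w|_L,\qquad|w\tilde w|_L\leq CL^{1/2}|w|_L|\tilde w|_L .
\end{equation}
Moreover $\sup_{x'}|w(\cdot,x')|_L\leq C\|w\|$, by the Sobolev inequality.

\medskip
{\it The unperturbed trajectory:} Let $b_j=(e^{i\tau H_1}\Phi_S)^j\psi$. We claim that $b_j=e^{i\Theta_j}z_j$, where $\Theta_j$ is real and, in every $\H^k(\R)$,
\begin{equation}\label{back}
\Theta_j=\sigma jS\rho+O(\tau S^3),\qquad z_j=\psi+O(\tau S^2).
\end{equation}
Indeed, if this holds for $j$, set $\Theta=\Theta_{j+1}=\Theta_j+\sigma S|z_j|^2$ and $z(t)=e^{-i\Theta}e^{it\tau H_1}e^{i\Theta}z_j$. Then $z_{j+1}=z(1)$, and
$$\partial_tz=i\tau H_1z+\tau\big(2\partial_1\Theta\,\partial_1+\partial_1^2\Theta\big)z+i\tau(\partial_1\Theta)^2z .$$
The operator on the right is skew-symmetric. The coefficients of its last two terms are $O(\tau S^2)$, with all their derivatives, and $\tau S^2\to0$. Commuting with $x_1^a\partial_1^b$, we find that $z(t)$ is bounded in every $\H^k(\R)$ for $0\leq t\leq1$. The equation then gives $z(1)-z(0)=O(\tau S^2)$, which proves the claim.

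We have $\tau S^3=O(L^{-5/4})$. Hence, with $b_j^0=e^{i\sigma jS\rho}\psi$,
$$[b_j]_L+[e^{i\sigma S|b_j|^2}]_L\leq C,\qquad[b_j-b_j^0]_L+[\Phi_Sb_j-b_{j+1}^0]_L\longrightarrow0 .$$

\medskip
{\it Growth of the perturbation:} Write $(e^{i\tau H_1}\Phi_S)^j\psi_L=b_j+w_j$ and $\eps_j=\eps S^j$, so that $\eps_j\leq\eps_J=1/L$. We prove by induction that, in the norm $|\cdot|_L$,
\begin{equation}\label{induc}
w_j=O(\eps_j),\qquad\Re(\ov{b_j}w_j)=\eps_j\rho P_j+o(\eps_j).
\end{equation}
This holds for $j=0$, since $W_L=\psi P_0$. If it holds for $j$, then by \eqref{prod}
\begin{equation}\label{dens}
|b_j+w_j|^2-|b_j|^2=2\eps_j\rho P_j+o(\eps_j).
\end{equation}
Let $j<J$, and denote by $h$ the left-hand side of \eqref{dens} multiplied by $\sigma S$. Then $|h|_L=O(\eps_{j+1})$, and $e^{ih}-1-ih=O(L^{1/2}\eps_{j+1}^2)$ by \eqref{prod}. Therefore
\begin{align*}
\Phi_S(b_j+w_j)-\Phi_Sb_j&=e^{i\sigma S|b_j|^2}\big((e^{ih}-1)b_j+e^{ih}w_j\big)\\
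&=2i\sigma\eps_{j+1}\,\rho P_j\,b_{j+1}^0+o(\eps_{j+1}).
\end{align*}
The amplitude $A=\rho\,p_{j,m}b_{j+1}^0$ has a fixed compact support, and its derivatives of order $l$ are $O(S^l)$. Consequently $V(t)=Ae^{im\Lambda\rho+it\alpha_m}$ satisfies $|\partial_tV-i\tau H_1V|_L=O(S/L)$ for $0\leq t\leq1$. The Duhamel formula yields
$$w_{j+1}=2i\sigma\eps_{j+1}\,\rho\,b_{j+1}^0\sum_mp_{j,m}e^{i\alpha_m}e^{im\Lambda\rho}+o(\eps_{j+1}).$$
Since $p_{j,-m}=\ov{p_{j,m}}$ and $\alpha_{-m}=\alpha_m$, we obtain
$$\Re(\ov{b_{j+1}}w_{j+1})=\eps_{j+1}\rho\sum_mG_mp_{j,m}e^{im\Lambda\rho}+o(\eps_{j+1}).$$
This is \eqref{induc} for $j+1$.

\medskip
{\it The last kick:} By \eqref{back} and \eqref{dens} with $j=J$, and since $L\tau S^2\to0$,
$$L|b_J+w_J|^2=L\rho+\chi f(\Lambda\rho-\sigma\phi)+o(1)\quad\text{in }L^2(\R).$$
Also $b_J+w_J=b_J^0+o(1)$ in $L^2(\R)$. Hence, with $y=\Lambda\rho-\sigma\phi$,
\begin{equation}\label{final}
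\gamma_L\psi_L=e^{i\sigma(y+\chi f(y))}e^{i\phi}\psi+o(1)
\end{equation}
in $L^2(\{|x'|\leq R\})$, for every $R$. The main term has modulus $|\psi|$, and $\|\gamma_L\psi_L\|_{L^2}\to\|\psi\|_{L^2}$. So \eqref{final} holds in $L^2(\R^d)$.

The region $\{\chi\neq1\}$ contributes at most $\delta/2$ to the distance between the main term and $e^{i\phi}\psi$. On $\{\chi=1\}$ we have $\partial_1\rho\neq0$. By the Riemann-Lebesgue lemma, the function $|e^{i\sigma(y+f(y))}-1|^2$ converges weakly there to its mean value over $\T$. By \eqref{saw}, this region also contributes at most $\delta/2$ in the limit.
\end{proof}

\section{The resonant system near the Gaussian}\label{sec4}

Let $\cN=\cN_L=\{n\in\N^d:L\leq|n|\leq L^3\}$. In this section we prove the following result.

\begin{prop}\label{prop-seed}
There exists $M_0\geq2d+5$, depending only on $d$, with the following property. Let $M\geq M_0$ and $\mu>0$, and let $v_L\in\operatorname{span}\{h_{2n}:n\in\cN_L\}$ satisfy $\|v_L\|=O(L^{d+2})$. Then there are words $\Gamma_L$ such that
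$$\big\|\Gamma_L(\mu h_0)-\mu h_0-L^{-M}v_L\big\|=o(L^{-M}).$$
\end{prop}

Complex conjugation exchanges the words for $\sigma=1$ and for $\sigma=-1$. Moreover $\Phi_s(\mu\psi)=\mu\Phi_{\mu^2s}\psi$. We can thus assume that $\sigma=\mu=1$. In this section the constants $C$ depend only on $d$, and $L$ is large.

\subsection{The equation for the Hermite coefficients}

By Lemma \ref{lem-trotter}, we may use the auxiliary control system
\begin{equation}\label{RS}
\dot\psi=\int_{\T^d}\big(1+2\Re(\zeta(t)e^{ik\cdot\theta})\big)Y_{\theta/4}(\psi)\,d\theta,\qquad k\in\N^d\setminus\{0\},\quad|\zeta(t)|\leq\frac12,
\end{equation}
on even functions, for as long as we wish. The index $k$ may be changed finitely many times. This system conserves the $L^2$ norm. Near the circle $\{e^{i\alpha}h_0\}$ we write
$$\psi=e^{i\alpha}\big((1-\|w\|_{L^2}^2)^{1/2}h_0+w\big),\qquad w=\sum_{a\neq0}w_ah_{2a},$$
and we set
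$$c(a,b)=\int_{\R^d}h_0^2h_{2a}h_{2b},\qquad c_0=c(0,0),\qquad\omega_a=2c(a,a)-c_0 .$$
Up to a phase which is independent of $a$, the rotation $R_{\theta/4}$ multiplies $h_{2a}$ by $e^{ia\cdot\theta}$. We expand the cubic term and integrate in $\theta$. This gives $\dot\alpha=c_0+O(\|w\|)$ and
\begin{equation}\label{modes}
\begin{aligned}
-i\dot w_a={}&\omega_aw_a+\zeta c(k,0)\mathbf 1_{a=k}+\zeta c(a,k-a)\ov{w_{k-a}}\\
&+2\zeta c(a,a-k)w_{a-k}+2\ov\zeta c(a,a+k)w_{a+k}+F_a ,
\end{aligned}
\end{equation}
where terms with an index outside $\N^d\setminus\{0\}$ are absent. The fields $Y_\theta$ are cubic and uniformly bounded on the unit ball of $\H$. Hence the linear part of \eqref{modes} is bounded on $\H$, and $\|\sum F_ah_{2a}\|\leq C\|w\|^2$ for small $w$, uniformly in $k$ and $\zeta$.

We denote by $\Omega$ the operator which multiplies $w_a$ by $\omega_a$. Then $e^{it\Omega}$ is an isometry of $\H$. The estimates that we need on $c(a,b)$ are in Lemma \ref{lem-coef}.

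\subsection{Amplification of one mode}

\begin{lem}\label{lem-squeeze}
There exists $C_1=C_1(d)$ such that the following holds for large $L$. Let $n\in\cN$, $T_0\geq L^{C_1}$, and $\xi\in\C$ with $|\xi|\leq L^4$. Assume that $w_n(0)\neq0$ and
$$T_04^{-|n|}\leq\|w(0)\|\leq e^{-|\xi|}T_0^{-3}.$$
Then there is a control $\zeta$ on $[0,T_0]$, with $k=2n$, such that
$$\big\|e^{-iT_0\Omega}w(T_0)-w(0)-(e^\xi-1)w_n(0)h_{2n}\big\|\leq L^{C_1}T_0^{-1}e^{|\xi|}\|w(0)\|.$$
\end{lem}

\begin{proof}
Let $p(t)=w_n(0)e^{\xi t/T_0}$, and choose
$$\zeta(t)=\zeta_0(t)e^{2i\omega_nt},\qquad\zeta_0=-\frac{i\xi}{T_0\,c(n,n)}\,\frac p{\ov p}.$$
By \eqref{c1} we have $|\zeta_0|\leq L^C/T_0\leq1/2$ and $|\dot\zeta_0|\leq L^C/T_0^2$. The function $y=e^{-it\Omega}w$ solves
$$\dot y=A(t)y+B(t)y+f,\qquad A(t)y=i\zeta_0c(n,n)\ov{y_n}\,h_{2n}.$$
Here $B$ collects the other linear terms, and $f$ collects the source term and the remainder. The operators $A$ and $B$ are real-linear. By \eqref{c2},
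$$\|f\|\leq C\|y\|^2+L^CT_0^{-1}4^{-|n|}.$$
We have $\|A\|\leq|\xi|/T_0$. Since $\dot p=i\zeta_0c(n,n)\ov p$, the propagator $U$ of $A$ satisfies
$$U(T_0,0)w(0)=w(0)+(e^\xi-1)w_n(0)h_{2n}.$$

Each term of $(By)_a$ is the product of $\zeta_0$ or $\ov{\zeta_0}$, of a bounded coefficient, of $y_b$ or $\ov{y_b}$, and of an oscillating factor $e^{i\nu t}$. There are two cases.

$\bullet$ If $b=2n-a$ and $a\neq n$, then $\nu=2\omega_n-\omega_a-\omega_b$. By \eqref{c4}, $|\nu|\geq L^{-C}$.

$\bullet$ If $b=a\mp2n$, then $\nu=\pm2\omega_n+\omega_b-\omega_a$. By \eqref{c1} we have $|\omega_b-\omega_a|\leq3c_0/4$, and $|2\omega_n|\geq c_0$ for large $L$. Thus $|\nu|\geq c_0/4$.

Let $Z(t)$ be obtained from $B(t)$ by dividing each term by the corresponding $i\nu$. The three maps $a\mapsto b$ are injective, and $\langle a\rangle\leq CL^3\langle b\rangle$. Hence, as operators on $\H$,
$$\|B\|+\|Z\|\leq L^C/T_0,\qquad\|\dot Z-B\|\leq L^C/T_0^2 .$$
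The function $\tilde y=y-Zy$ satisfies
$$\partial_t\tilde y-A\tilde y=(B-\dot Z+AZ-ZA-ZB)y+(1-Z)f .$$
As long as $\|y\|\leq T_0^{-2}$, the right-hand side has norm at most $L^CT_0^{-2}(\|\tilde y\|+\|w(0)\|)$. If $C_1$ is large enough, the Gr\"onwall lemma gives
$$\|y(t)\|\leq2\|\tilde y(t)\|\leq Ce^{|\xi|t/T_0}\|w(0)\|\leq CT_0^{-3}.$$
By continuity this bound holds on all of $[0,T_0]$. The Duhamel formula then gives
$$\|\tilde y(T_0)-U(T_0,0)\tilde y(0)\|\leq L^CT_0^{-1}e^{|\xi|}\|w(0)\|.$$
Replacing $\tilde y$ by $y$ produces an error of the same size.
\end{proof}

\subsection{Proof of Proposition \ref{prop-seed}}

Fix $q\geq\max(C_1,d+3)$, depending only on $d$, such that for large $L$ and all $n\in\cN$
$$N:=\#\cN\leq L^q,\quad\|h_{2n}\|\leq L^q,\quad c(n,n)\geq3L^{-q},\quad|c(n,0)|\geq L^{-q}2^{-|n|}.$$
We set
$$M_0=78q,\qquad\eps=L^{-M},\qquad\tau=L^{-7q},\qquad T_0=L^{21q}.$$
Write $v_L=\sum v_nh_{2n}$. After a modification of size $o(1)$ in $\H$, we can assume that $|v_n|\geq L^{-3q}$ for all $n\in\cN$, and that $\|v_L\|\leq2L^q$. The set $\cN$ is connected in the lattice $\Z^d$. We can therefore list its elements as $n^1,\dots,n^N$, in such a way that each $n^j$ with $j\geq2$ is a nearest neighbour of an earlier element.

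We start from $w(0)=0$ and proceed in $N$ stages of length $\tau+T_0$. Let $t_j=j(\tau+T_0)$, $y=e^{-it\Omega}w$, and $\tilde v_n=e^{-it_N\omega_n}v_n$. We shall arrange that
\begin{equation}\label{stage}
\Big\|y(t_j)-\eps\sum_{l\leq j}\tilde v_{n^l}h_{2n^l}\Big\|\leq j\eps L^{-5q}.
\end{equation}
In stage $j$, a constant control with $|\zeta|=1/2$ is first applied during a time $\tau$, to put some mass on the mode $n=n^j$. Then Lemma \ref{lem-squeeze} is applied, where $\xi$ is the principal logarithm of $\eps\tilde v_n/y_n$.

For the first part we use the following consequence of \eqref{modes}. Let $D=\|w\|+\|c(k,0)h_{2k}\|$ at the beginning of the stage, and assume that $D\leq\tau$. Then, over the time $\tau$,
\begin{equation}\label{euler}
\text{the increment of }w\text{ is }\ i\tau X+O(\tau^2D),
\end{equation}
where $X=O(D)$ is the initial value of the right-hand side of \eqref{modes}, without $F$.

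\medskip
{\it The first stage:} Take $k=n=n^1$ and $\zeta=1/2$. By \eqref{euler},
$$w(\tau)=\tfrac i2\tau c(n,0)h_{2n}+O\big(\tau^2\|c(n,0)h_{2n}\|\big).$$
Thus $|w_n(\tau)|$ is comparable to $\tau|c(n,0)|$, and $\|w(\tau)\|\leq CL^q|w_n(\tau)|$. In particular $\|w(\tau)\|$ is exponentially small in $L$, but larger than $T_04^{-|n|}$. Moreover $|\xi|\leq CL^3$, and
$$e^{|\xi|}\|w(\tau)\|\leq e^\pi\eps|v_n|\frac{\|w(\tau)\|}{|w_n(\tau)|}\leq C\eps L^{2q}\leq T_0^{-3}.$$
Lemma \ref{lem-squeeze} applies, and gives \eqref{stage} for $j=1$.

\medskip
{\it The next stages:} Assume \eqref{stage} for $j-1$. Let $n=n^j$, and let $a$ be an earlier neighbour of $n$. At time $t_{j-1}$ we have
$$\|w\|\leq3\eps L^q,\qquad|w_a|\geq\eps L^{-3q}/2 .$$
Take $k=a+n$. By \eqref{c2}, $D\leq4\eps L^q\leq\tau$. During the time $\tau$, the function $y$ therefore varies by $O(\eps L^{-6q})$.

The component $X_n$ is an affine function of $(\zeta,\ov\zeta)$, in which the coefficient of $\zeta$ is $c(n,a)\ov{w_a}$. Multiply $w_n(t_{j-1}+\tau)$ by $\ov\zeta$, and average over the circle $|\zeta|=1/2$. By \eqref{euler} and \eqref{c3}, there is a value of $\zeta$ for which
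$$|w_n(t_{j-1}+\tau)|\geq\frac\tau2|c(n,a)w_a|-C\tau^2D\geq\eps L^{-12q}.$$
Now both $|y_n|$ and $\eps|\tilde v_n|$ lie between $\eps L^{-12q}$ and $4\eps L^q$. Hence $e^{|\xi|}\leq CL^{13q}$, and
$$T_04^{-|n|}\leq\|w\|,\qquad e^{|\xi|}\|w\|\leq C\eps L^{14q}\leq T_0^{-3}.$$
Lemma \ref{lem-squeeze} replaces $y_n$ by $\eps\tilde v_n$, up to an error $O(\eps L^{-6q})$ in $\H$. This proves \eqref{stage}.

\medskip
{\it Conclusion:} For $j=N$ we get $w(t_N)=\eps v_L+o(\eps)$. Since $\|w(t_N)\|^2=o(\eps)$, the solution of \eqref{RS} satisfies $\psi(t_N)=e^{i\alpha}(h_0+\eps v_L+o(\eps))$. By Lemma \ref{lem-trotter}, the same is true of the image of $h_0$ under some word. We remove the phase by first applying a rotation, since $e^{itH}h_0=e^{idt}h_0$. \qed

\section{Proof of the controllability results}

For $\psi_0\in L^2$, let $\cO(\psi_0)$ be the closure in $L^2$ of $\{\gamma\psi_0:\gamma\text{ a word}\}$. Words are continuous on $L^2$. Hence $\cO(\psi_0)$ is stable under words, and $\psi\in\cO(\psi_0)$ implies $\cO(\psi)\subset\cO(\psi_0)$.

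In Theorem \ref{thm1}, one inclusion follows from the conservation of mass and evenness. By Proposition \ref{prop-words}, it remains to show that $\cO(\psi_0)$ contains every even function of norm $\mu$.

\subsection{Proof of Theorem \ref{thm1} for the Gaussian}

Let $g=\mu h_0$. By Lemma \ref{lem-masks}, it is enough to prove that $\cO(g)$ is stable under multiplication by $e^{i\phi}$, for every even, real, measurable $\phi$. By density, we only have to show that $e^{i\phi}\psi\in\cO(g)$ when $\psi=\gamma g$ for a word $\gamma$, and when $\phi\in\mathcal C_c^\infty$ is even.

By Lemma \ref{lem-analytic}, $\rho=|\psi|^2$ is real-analytic. It is also integrable and non-zero, so $\partial_1\rho\neq0$ almost everywhere. Fix $\delta>0$, and fix $J$ such that $M=1+J/4\geq M_0$. Let $W_L$ and $\gamma_L$ be given by Proposition \ref{prop-ampli}, and let $\eps=L^{-M}$. We have
\begin{equation}\label{freq}
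\|W_L\|_{\H^k}\leq C_kL^k\qquad\text{for all }k\in\Z .
\end{equation}
For $k<0$ this follows from integrations by parts in $x_1$, since $\partial_1\rho\neq0$ on the supports of the $a_m$.

The inverse of the differential $D\gamma(g)$ is a composition of rotations and of maps $w\mapsto Aw+B\ov w$, where $A$ and $B$ are bounded with all their derivatives. It is therefore bounded on $\H^k$ for all $k\in\Z$. Thus the even function $V_L=D\gamma(g)^{-1}W_L$ also satisfies \eqref{freq}. Let $v_L$ be its projection on the modes $h_{2n}$ with $n\in\cN_L$. For every $k\geq d+2$,
$$\|V_L-v_L\|\leq CL^{(d+2+k)/2}\|V_L\|_{\H^{-k}}+CL^{3(d+2-k)/2}\|V_L\|_{\H^k},$$
and this tends to $0$ if $k$ is large enough. Moreover $\|v_L\|=O(L^{d+2})$.

Proposition \ref{prop-seed} provides words $\Gamma_L$ such that $\Gamma_Lg=g+\eps V_L+o(\eps)$ in $\H$. Since $\eps\|V_L\|^2\to0$, the Taylor formula gives
$$\gamma\Gamma_Lg=\psi+\eps W_L+o(\eps)\quad\text{in }\H .$$
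By Proposition \ref{prop-ampli}, $\limsup\|\gamma_L\gamma\Gamma_Lg-e^{i\phi}\psi\|_{L^2}\leq\delta$. As $\delta$ is arbitrary, $e^{i\phi}\psi\in\cO(g)$. \qed

\subsection{Proof of Theorem \ref{thm1} for the ground state}

Here $\sigma=1$ and $d\leq3$. We switch off the non-linearity adiabatically. For $0\leq\kappa\leq1$ set
$$Q(\psi)=\int_{\R^d}|\psi|^4,\qquad E_\kappa(\psi)=\langle H\psi,\psi\rangle+\frac\kappa2Q(\psi).$$
We use two known facts. First, $E_\kappa$ has a minimiser $g_\kappa>0$ on the sphere $\|\psi\|_{L^2}=\mu$. It is unique up to a constant phase and belongs to $\Sch$ (see \cite{LSY}; the proof is the same for $d=1,2$). Second, the equation
\begin{equation}\label{kappa}
\dot\psi=i(H+\kappa|\psi|^2)\psi
\end{equation}
is globally well-posed in $\H$ and conserves $E_\kappa$ (see \cite{Carles}, and \cite[Proposition 1.6]{CT} for $d=3$).

We have $g_0=\mu h_0$. In view of the previous subsection, it is enough to show that $\cO(g_1)$ contains $e^{i\alpha}g_0$ for some $\alpha$.

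\medskip
{\it Coercivity:} Write $g=g_\kappa$, and let $e\in\R$ be such that $A_-=H+\kappa g^2-e$ annihilates $g$. Set $A_+=A_-+2\kappa g^2$. On the sphere,
$$\eta_\kappa(\psi):=E_\kappa(\psi)-E_\kappa(g)=\langle A_-\psi,\psi\rangle+\frac\kappa2\int_{\R^d}(|\psi|^2-g^2)^2 .$$
Since $g>0$, the lowest eigenvalue of $A_-$ is $0$, and it is simple. By uniqueness and compactness, $\kappa\mapsto g_\kappa$ is continuous in $\H^1$. Hence $A_+\geq A_-\geq cH$ as quadratic forms on $g^\perp$, uniformly in $\kappa$.

It follows that if $\eta=\eta_\kappa(\psi)\leq1$, then up to a constant phase $\psi=g+a+ib$, where $a$ and $b$ are real and
$$\|a\|_{\H^1}+\|b\|_{\H^1}\leq C\sqrt\eta,\qquad\langle a,g\rangle=O(\eta),\qquad\langle b,g\rangle=0 .$$
In particular
\begin{equation}\label{Q}
Q(\psi)-Q(g)=4\langle a,g^3\rangle+O(\eta)=O(\sqrt\eta).
\end{equation}

\medskip
{\it Averaging:} By the Lax-Milgram lemma, there is a real $f\in g^\perp$ with $\|f\|_{\H^1}\leq C$ and $A_+f-g^3\in\R g$. The function $I(\psi)=\Im(\langle\psi,f\rangle\langle g,\psi\rangle)$ is bounded on the sphere, and invariant under constant phases. We have
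$$(H-e+\kappa|\psi|^2)\psi=A_+a+iA_-b+O(\eta)\quad\text{in }\H^{-1},$$
and $\langle\psi,f\rangle=O(\sqrt\eta)$. Along a solution of \eqref{kappa} we therefore get
$$\frac d{dt}I(\psi)=\mu^2\langle a,A_+f\rangle+O(\eta)=\frac{\mu^2}4\big(Q(\psi)-Q(g)\big)+O(\eta).$$
The quantity $\eta$ is conserved. Averaging over a long time interval, we find $t\geq0$ such that $Q(\psi(t))\geq Q(g)-C\eta$.

\medskip
{\it Iteration:} For small $\delta\in(0,\kappa]$, and for every $\psi$ on the sphere,
$$\eta_{\kappa-\delta}(\psi)=\eta_\kappa(\psi)-\frac\delta2\big(Q(\psi)-Q(g_\kappa)\big)+\eta',\qquad\eta'=\eta_{\kappa-\delta}(g_\kappa).$$
Taking $\psi=g_{\kappa-\delta}$ and using \eqref{Q}, we find
$$\eta'\leq\frac\delta2\big(Q(g_{\kappa-\delta})-Q(g_\kappa)\big)\leq C\delta\sqrt{\eta'},$$
so that $\eta'\leq C\delta^2$. At the time $t$ found above, we thus have
$$\eta_{\kappa-\delta}(\psi(t))\leq(1+C\delta)\eta_\kappa(\psi(0))+C\delta^2 .$$
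Let $1/\delta$ be a large integer. Starting from $g_1$, we apply this step successively with $\kappa=1,1-\delta,\dots,\delta$. We reach a state with $\eta_0=O(\delta)$, and this state belongs to $\cO(g_1)$ by Lemma \ref{lem-trotter}. Letting $\delta\to0$, we conclude by coercivity. \qed

\subsection{Proof of Theorem \ref{thm2}}

We first prove the following statement.

\smallskip
$(*)$ {\it Let $V\subset\Sch$ be open, $\psi\in V$, $\delta>0$, and let $\phi$ be real and measurable. Then there is a word $\gamma$, made of kicks and rotations $e^{itH_1}$, such that $\gamma V$ contains a point at $L^2$ distance less than $\delta$ from $e^{i\phi}\psi$.}
\smallskip

By density, we may assume that $\phi\in\mathcal C_c^\infty$ and that $\psi$ is a non-zero finite combination of Hermite functions. For some $k\geq1$, the set $V$ contains all Schwartz functions which are close enough to $\psi$ in $\H^k$. Apply Proposition \ref{prop-ampli} with $J=4k$ and $\delta/2$. Then $\|\eps W_L\|_{\H^k}=O(1/L)$, so $\psi_L=\psi+\eps W_L$ belongs to $V$ for large $L$. This proves $(*)$.

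Let $(f_l)$ be a dense sequence in the unit sphere of $L^2$. For $T,\delta>0$, let $U_{l,T,\delta}$ be the set of the $\psi_0\in\Sch\setminus\{0\}$ from which \eqref{GP1} reaches, at time $T$, a state at distance less than $5\delta$ from $\|\psi_0\|_{L^2}f_l$. This set is open, by continuous dependence on the initial condition. We show that it is dense.

Let $V$ be an open neighbourhood in $\Sch\setminus\{0\}$ of some $\psi_0$. We can assume that the $L^2$ norm varies by less than $\delta$ on $V$. Apply Lemma \ref{lem-masks} to $e^{iTH'}\psi_0$ and $\|\psi_0\|_{L^2}f_l$. For small $t\in(0,T)$, we obtain phases $\phi_1,\phi_2$ such that
$$\big\|e^{i\phi_2}e^{itH}e^{i\phi_1}e^{i(T-t)H'}\psi_0-\|\psi_0\|_{L^2}f_l\big\|_{L^2}<2\delta .$$
Words map open subsets of $\Sch$ to open sets, so we can apply $(*)$ twice. We find $\psi_0'\in V$ and words $\gamma_1,\gamma_2$ such that
$$\big\|\gamma_2e^{itH}\gamma_1e^{i(T-t)H'}\psi_0'-\|\psi_0\|_{L^2}f_l\big\|_{L^2}<4\delta .$$
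Proposition \ref{prop-words} $(ii)$ shows that $\psi_0'\in U_{l,T,\delta}$.

By the Baire theorem, $\mathcal G=\bigcap_{l,j,k\geq1}U_{l,1/j,1/k}$ is a dense $G_\delta$ set. For $\psi_0\in\mathcal G$, the attainable set is dense in the sphere at each time $1/j$. For a general $T$, choose $1/j<T$. By Proposition \ref{prop-words} $(ii)$, the remaining time can be used to approximate the unitary map $e^{i(T-1/j)H'}$, which preserves density. \qed

\appendix
\section{Some properties of the harmonic oscillator}

\begin{lem}\label{lem-coef}
The coefficients $c(a,b)=\int h_0^2h_{2a}h_{2b}$ are bounded. For $a,b,n\in\N^d$, and with $C=C(d)$,
\begin{align}
&c(a,a)\geq C^{-1}\langle a\rangle^{-d/2},\quad c(a,a)\leq\tfrac38c_0\ \text{ if }a\neq0,\quad\lim_{|a|\to\infty}c(a,a)=0,\label{c1}\\
&C^{-1}\langle a\rangle^{-d/4}2^{-|a|}\leq|c(a,0)|\leq2^{-|a|},\label{c2}\\
&|c(a,b)|\geq c(a,a)/3\quad\text{if $a$ and $b$ are nearest neighbours},\label{c3}\\
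&c(a,a)+c(b,b)-2c(n,n)\geq C^{-1}\langle n\rangle^{-2-d/2}\quad\text{if }a+b=2n,\ a\neq n.\label{c4}
\end{align}
\end{lem}

\begin{proof}
We have $|c(a,b)|\leq\|h_0\|_{L^\infty}^2$. Each coefficient is a product of one-dimensional coefficients, and for $d=1$ the formula \cite[7.374.2]{GR} gives
$$|c(a,b)|=\frac{\Gamma(a+b+\frac12)}{\pi\sqrt{2\,(2a)!\,(2b)!}},\qquad c_0=(2\pi)^{-1/2}.$$
Let $\beta(j)=4^{-j}\binom{2j}j$. This sequence is decreasing and comparable to $\langle j\rangle^{-1/2}$, and $\beta(2)=3/8$. For $d=1$ we obtain
$$c(a,a)=c_0\beta(2a),\qquad|c(a,0)|=c_02^{-a}\beta(a)^{1/2},$$
$$\frac{|c(a,a+1)|}{c(a,a)}=\frac{2a+\frac12}{\sqrt{(2a+1)(2a+2)}}\geq\frac1{\sqrt8}.$$
This gives \eqref{c1}, \eqref{c2} and \eqref{c3}. Next,
$$\frac{\beta(2j+2)}{\beta(2j)}=\Big(1-\frac1{4j+2}\Big)\Big(1-\frac1{4j+4}\Big).$$
Thus the second difference of $j\mapsto\log\beta(2j)$ at a point $j\geq1$ is at least $1/(4j^2)$. Under the assumptions of \eqref{c4}, it follows in any dimension that $c(a,a)c(b,b)\geq c(n,n)^2e^{1/(4|n|^2)}$. We conclude by the inequality of arithmetic and geometric means.
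\end{proof}

In the last two lemmas we use Mehler's formula, in the form
\begin{equation}\label{mehler}
e^{itH_j}=e^{i\beta x_j^2}e^{-i\tau\partial_j^2}e^{i\beta x_j^2},\qquad\beta=\tfrac12\tan t,\quad\tau=\tfrac12\sin2t,\quad|t|<\tfrac\pi2 .
\end{equation}
The first one is a simple variant of the transport argument of \cite{BP2}.

\begin{lem}\label{lem-masks}
Let $f,g\in L^2(\R^d)$ have the same norm, and let $\delta>0$. For every small enough $t>0$, there are real measurable functions $\phi_1,\phi_2$ such that
$$\|e^{i\phi_2}e^{itH}e^{i\phi_1}f-g\|_{L^2}<\delta .$$
If $f$ and $g$ are even, then $\phi_1$ and $\phi_2$ can be chosen even.
\end{lem}

\begin{proof}
We can assume that $f,g\geq0$, and it suffices to make $|e^{itH}e^{i\phi_1}f|$ close to $g$. By density we can also assume that
$$f=a\sum_{l=1}^N|Q_l|^{-1/2}\mathbf 1_{Q_l},\qquad g=a\sum_{l=1}^N|Q'_l|^{-1/2}\mathbf 1_{Q'_l},$$
with the same $a$ and $N$, where each family consists of disjoint cubes parallel to the axes. Indeed, approximate $f$ and $g$ by step functions of equal norms. Fill each step almost entirely with cubes carrying a small mass $a^2$, and discard the surplus cubes. In the even case, do this in the positive orthant and reflect.

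Let $x\mapsto\lambda_lx+c_l$, with $\lambda_l>0$, map $Q_l$ onto $Q'_l$. Set $p_l(x)=(\lambda_l-1)|x|^2/4+c_l\cdot x/2$. Completing the square in the kernel of $e^{-i\tau\Delta}$ gives, for $h\in L^2$,
$$\big|e^{-i\tau\Delta}(e^{-ip_l/\tau}h)\big|(x)=\lambda_l^{-d/2}\big|e^{-i\tau\Delta/\lambda_l}h\big|\Big(\frac{x-c_l}{\lambda_l}\Big).$$
Choose $\phi_1=-\beta|x|^2-p_l/\tau$ on $Q_l$, and $\phi_1=0$ elsewhere. By \eqref{mehler}, the modulus of $e^{itH}(e^{i\phi_1}f\mathbf 1_{Q_l})$ tends in $L^2$ to $g\mathbf 1_{Q'_l}$ as $t\to0$. The cubes $Q'_l$ are disjoint, so the modulus of the sum tends to $g$. In the even case $\phi_1$ is even, and hence so is $e^{itH}e^{i\phi_1}f$.
\end{proof}

\begin{lem}\label{lem-analytic}
For every word $\gamma$ and every $\mu>0$, the function $\gamma(\mu h_0)$ is real-analytic.
\end{lem}

\begin{proof}
Consider the class of functions which, for some $\eta>0$, extend holomorphically to the tube $\{|\Im z|<\eta\}$ and satisfy there $|f(z)|\leq Ce^{-\eta|\Re z|}$. It contains $\mu h_0$. It is stable under kicks, because $|f|^2$ extends to the bounded holomorphic function $f(z)\ov{f(\ov z)}$. It is stable under dilations, and under multiplication by $e^{i\beta x_j^2}$ after shrinking the tube. It is stable under partial Fourier transforms, by a shift of the contour. By \eqref{mehler}, every rotation is a composition of maps of these last three types, up to a constant factor.
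\end{proof}

\end{document}
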